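\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand\pd{\partial}
\newcommand\ep{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand\cB{{\mathcal B}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cG{{\mathcal G}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cN{{\mathcal N}}
\newcommand\cP{{\mathcal P}}
\newcommand\cR{{\mathcal R}}
\newcommand\cS{{\mathcal S}}
\newcommand\cT{{\mathcal T}}
\newcommand\sff{{\mathsf f}}
\newcommand\sg{{\mathsf g}}
\newcommand\sH{{\mathsf H}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}

\begin{document}

\title[Structured Prandtl flows in three space variables]
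{Nonlinear stability and instability of structured Prandtl flows in three space variables}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Liu, Wang and Yang constructed monotone solutions of the three dimensional Prandtl equations without secondary flow, and proved their linear stability in Sobolev spaces. We study the nonlinear problem. These flows are Lipschitz stable among classical solutions that obey a gradient bound. When they are of Gevrey class $2$, they persist on their whole time interval under small Gevrey perturbations without any structure. For merely smooth layers and perturbations, persistence holds after a correction of the data of infinite order. In contrast, every smooth structured flow under a Gevrey outer flow is nonlinearly unstable in every Sobolev space: there are exact solutions whose initial and boundary data converge to those of the flow, while their velocities fail to converge in $L^1$ at each small positive time.
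\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A fluid of small viscosity moving along a rigid wall adjusts to the no-slip condition inside a thin layer, whose leading order motion obeys the equations of Prandtl \cite{prandtl}. These equations have no tangential diffusion, and the normal velocity carries one more tangential derivative than the other unknowns. In two space variables this loss is compensated when the tangential velocity is monotone in the normal direction. Local well-posedness then follows from the Crocco transformation \cite{Ole} or from energy estimates \cite{AWXY,MW}, and solutions are global under a favorable pressure \cite{XZ,XZZ,JLY}.

In three space variables the tangential velocity may turn with the distance to the wall. In the presence of this secondary flow, general data have been treated only in the analytic class \cite{Samm} and in Gevrey classes of index at most $2$ \cite{LY,LMY}; see \cite{PX} for the lifespan of small solutions. The equations, posed for $0<t\le T$, $(x,y)\in D$ and $z>0$, are
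\begin{equation}\label{pr}
\begin{cases}
\pd_t u+(u\pd_x+v\pd_y+w\pd_z)u+\pd_xp=\pd_z^2u,\\
\pd_t v+(u\pd_x+v\pd_y+w\pd_z)v+\pd_yp=\pd_z^2v,\\
\pd_xu+\pd_yv+\pd_zw=0,\\
(u,v,w)|_{z=0}=0,\quad\lim\limits_{z\to+\infty}(u,v)=(U,kU).
\end{cases}
\end{equation}
Here $D$ is a smooth bounded domain with outward normal $\vec n$, or a torus. The outer flow $(U,k,p)(t,x,y)$ satisfies $\inf U>0$ and Bernoulli's law
\begin{equation}\label{bern}
(\pd_t+U\Gamma)(U,kU)+\nabla_{x,y}p=0,\qquad\Gamma=\pd_x+k\pd_y .
\end{equation}

Liu, Wang and Yang \cite{LWY} obtained a theory in finite smoothness under the following condition.
\begin{enumerate}
\item[(H)] The function $k$ does not depend on $t$, and $\Gamma k=0$, $\pd_yp=k\pd_xp$.
\end{enumerate}
They prescribe data at $t=0$ and over the inflow boundary $\gamma_-=\{(x,y)\in\pd D:(1,k)\cdot\vec n<0\}$. Their main theorem states that compatible monotone data with $v=ku$ generate a unique local classical solution with $v=ku$, and that this solution is \emph{linearly} stable in Sobolev spaces under all three dimensional perturbations. We call a monotone solution with (H) and $v=ku$ a \emph{structured flow}. Global weak solutions of this type were built in \cite{LWY2}. The question addressed here is the following.
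\begin{enumerate}
\item[(MP)] Is a structured flow stable for the \emph{nonlinear} equations \eqref{pr}, under perturbations that destroy its structure?
\end{enumerate}

To state the answer, we describe a solution with $\pd_zu>0$ by the variable $\eta\ge0$ and the unknown $W=(Q,G)(t,x,y,\eta)$ defined by
\begin{equation}\label{defW}
u=U\tanh\eta,\qquad Q=(\pd_z\eta)^2=\Big(\frac{U\pd_zu}{U^2-u^2}\Big)^2,\qquad G=\frac{U^2(v-ku)}{U^2-u^2}.
\end{equation}
For all solutions below, $Q$ lies between two positive constants. This is the hypothesis of \cite{LWY} that $\pd_zu$ is comparable to $U-u$. A structured flow is written $W^s=(Q^s,0)$.

Let $\Omega=D\times\R_+$ and $\nabla=\nabla_{x,y,\eta}$. The space $C^s$ consists of functions with bounded continuous derivatives up to order $s$, and \emph{smooth} means $C^s$ for every $s$. A solution is \emph{classical} if $Q$ is Lipschitz, $Q_{\eta\eta}$ is bounded and $G\in C^2$. The solutions of \cite{LWY} are classical: their Crocco unknown $\pd_zu/U$ is comparable to $1-u/U$, and it is a uniform limit of functions with uniformly bounded second derivatives \cite[Section 2]{LWY}.

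\begin{theorem}[Stability of classical solutions]\label{thm1}
Let the outer flow be $C^3$ and satisfy (H), and let $W^s$ be a classical structured flow on $[0,T]$. For every $M$ there is $C$ with the following property. If $W$ is a classical solution with the same outer flow and
\begin{equation}\label{apriori}
M^{-1}\le Q\le M,\qquad|G|+|\nabla Q|+|\nabla G|\le M,
\end{equation}
then $\mathsf e=|Q-Q^s|^2+|G|^2+|\nabla G|^2$ satisfies, for $0\le t\le T$,
\begin{multline*}
\|(u-u^s,v-ku^s)(t)\|_{L^1(\Omega)}^2+\int_\Omega\mathsf e(t)e^{-\eta}\\
\le C\int_\Omega\mathsf e(0)e^{-\eta}+C\int_0^t\!\!\int_{\pd D\times\R_+}\big((u,v)\cdot\vec n\big)_-\,\mathsf e\,e^{-\eta}.
\end{multline*}
\end{theorem}

The next theorem produces the perturbed solutions. Put
\[
[F]_{\rho,r}=\sup_{\alpha,\ i+j\le r}\frac{\rho^{|\alpha|}}{(|\alpha|!)^2}\|\pd_{x,y}^\alpha\pd_t^i\pd_\eta^jF\|_{L^\infty}.
\]
A function is \emph{Gevrey} if it is defined for $(x,y)$ near $\overline D$ and $[F]_{\rho,r}<\infty$ for some $\rho>0$ and all $r$. Smooth initial data are \emph{compatible} if the time derivatives at $t=0$ computed from the equations satisfy the time derivatives of the wall conditions. We write $O(\ep^\infty)$ for a quantity that is $O(\ep^j)$ for every $j$.

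\begin{theorem}[Existence and stability without the special structure]\label{thm2}
Let $D$ be convex and $E\subset D$ be compact, or let $E=D=\T^2$. Let $W^s$ be a smooth structured flow on $[0,T]$ with a Gevrey outer flow, and let $s\ge3$.
\begin{enumerate}
\item[(1)] Suppose that $Q^s$ is Gevrey. There is $r=r(s)$, and for each $\rho>0$ there are $\ep_0,C>0$, such that the following holds. Let $(\tilde U,\tilde k,\tilde p)$ be a smooth solution of \eqref{bern}, not required to satisfy (H), and let $W_0$ be compatible with it. Assume that
\[
F=(\tilde U-U,\ \tilde k-k,\ \tilde p-p,\ W_0-W^s|_{t=0})
\]
vanishes for $(x,y)\notin E$, and that $\ep=[F]_{\rho,r}\le\ep_0$. Then \eqref{pr} with the perturbed outer flow has a solution on all of $[0,T]$ such that
\[
W|_{t=0}=W_0,\qquad W=W^s\ \text{ over }\gamma_-,\qquad\|W-W^s\|_{C^s}\le C\ep .
\]
\item[(2)] Suppose only that $Q^s$ is smooth, and keep the outer flow fixed. Let $W_0^\ep$ be compatible data such that $\ep^{-1}(W_0^\ep-W^s|_{t=0})$ vanishes for $(x,y)\notin E$ and is bounded in every $C^r$. For each $\theta\in(0,1)$ and small $\ep$ there are solutions $W^\ep$ on $[0,T]$ with $\|W^\ep-W^s\|_{C^s}\le C\ep^\theta$ and
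\[
\|W^\ep|_{t=0}-W_0^\ep\|_{C^s}+\|W^\ep-W^s\|_{C^s([0,T]\times\gamma_-\times\R_+)}=O(\ep^\infty).
\]
\end{enumerate}
\end{theorem}

The full nonlinear counterpart of \cite{LWY} would be stability in some space of finite smoothness, with no a priori bound and no correction of the data. Our main result is that this fails, and that it fails at each smooth flow.

\begin{theorem}[Nonlinear instability]\label{thm3}
Let $D$ be any smooth bounded domain, and let $W^s$ be any smooth structured flow with a Gevrey outer flow. For every $s\ge3$ there are $t_0,c,\sigma>0$ and solutions $W^i\in C^s([0,t_0]\times\overline\Omega)$, $i\ge1$, with the same outer flow, such that:
\begin{enumerate}
\item[(1)] all derivatives of $W^i-W^s$ of order at most $s$ tend to zero as $i\to\infty$, uniformly on $\{t=0\}$ and on the whole lateral boundary $[0,t_0]\times\pd D\times\R_+$;
\item[(2)] for every $t\in(0,t_0]$,
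\[
\liminf_{i\to\infty}\|u^i(t)-u^s(t)\|_{L^1(\Omega)}\ge c\,t^{\sigma+1};
\]
\item[(3)] $G^i\to0$ uniformly, and $Q^i$, $1/Q^i$, $\pd_\eta Q^i$, $\Gamma Q^i$ and $\nabla G^i$ are bounded uniformly in $i$.
\end{enumerate}
\end{theorem}

\begin{remark}
(1) Since $1-\tanh\eta$ decays exponentially, the data of $(u^i,v^i)$ converge in $C^s$ and in $H^s$, with any polynomial weight in $z$. So the solution does not depend continuously on the data, from any of these spaces into $L^1$.

(2) By Theorem \ref{thm3}(3), Theorem \ref{thm1} becomes false if a single bound is removed from \eqref{apriori}, namely the bound on the derivative of $Q$ across the streamlines.

(3) In the local Gevrey theory \cite{LY,LMY}, the existence time depends on the Gevrey radius. In Theorem \ref{thm2}(1), both $T$ and $\rho$ are arbitrary. Part (2) gives exact solutions with secondary flow near layers that have no Gevrey regularity. We make no uniqueness claim in Theorem \ref{thm2}.

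(4) The constants in Theorem \ref{thm3} depend on $s$. We do not decide whether the same separation occurs for data that converge in $C^\infty$, or in a Gevrey class of index larger than $2$.
\end{remark}

The instability works as follows. A cross flow of size $\mu$ and spanwise wavelength $\mu$ creates a normal velocity of order one. This lifts the layer and produces streaks in $u$, as in the lift-up effect of \cite{EP}. Such a cross flow is not small in $C^1$, so it must be generated by the dynamics. We start from a slowly varying cross flow of size $\mu$, whose profile is a concentrated dipole solution of the heat equation. In self-similar variables the dipole is a steady state, with eigenvalues of arbitrarily large real part when its strength is large. It therefore amplifies a seed that is smaller than any prescribed power of $\mu$.

The paper is arranged as follows. Section 2 derives the equations for $W$ and proves Theorem \ref{thm1}. Section 3 shows that approximate solutions can be corrected to exact ones, uniformly in the scales involved, and proves Theorem \ref{thm2}. Section 4 deduces Theorem \ref{thm3} from the existence of suitable approximate solutions, which are constructed in Section 5.

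We close with earlier work on instability and the sources of our methods. G\'erard-Varet and Dormy \cite{GVD} discovered that a nondegenerate critical point of a shear flow makes the linearized two dimensional equations ill-posed. See \cite{GVN,GN,DK2} for further results, and \cite{DK} for the link with the harmonic oscillator. Their mechanism lies behind Lemma \ref{lem-spec}. In three variables, \cite{LWY3} proves linear ill-posedness, and failure of Lipschitz well-posedness, at shear flows \emph{with} secondary flow. Theorem \ref{thm3} concerns the complementary, linearly stable class, and is not limited to shear flows. Stability in finite smoothness for the steady equations is the subject of \cite{SWY}. The preprint \cite{QL} announces Sobolev stability near monotone shear flows in polynomially weighted spaces; by Theorem \ref{thm3}, no such statement holds in the setting of \cite{LWY}.

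The unknown $v-ku$ and its equation come from \cite{LWY}. Reaching the index $2$ by giving different unknowns different amounts of regularity is an idea of \cite{DGV,LY,LMY}. The use of approximate solutions of high order follows Grenier \cite{Gre}, and the use of an instability in self-similar variables follows \cite{JS,Vis}.

\section{Stability of classical solutions}

\subsection{Crocco transformation}

In this subsection (H) is not assumed. Write $\zeta=\tanh\eta$, $\zeta'=1-\zeta^2$, and
\[
\cP=\pd_t+u\pd_x+v\pd_y+w\pd_z-\pd_z^2,\qquad b=\cP\eta .
\]
On functions of $(t,x,y,\eta)$, the chain rule gives
\[
\cP=\cT+b\pd_\eta-Q\pd_\eta^2,\qquad\cT=\pd_t+\zeta U\Gamma+\zeta'G\pd_y .
\]
By \eqref{bern}, the first equation $\cP(U\zeta)=-p_x$ of \eqref{pr} is equivalent to
\begin{equation}\label{defb}
b=\frac{\zeta\,\Gamma U-p_x/U}{1+\zeta}-2\zeta Q-\zeta\frac{U_y}UG .
\end{equation}
Given the first equation, the second one is equivalent to
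\[
\cP(v-ku)+k_yu(v-ku)=(U-u)k_t+(U^2-u^2)\Gamma k .
\]
Differentiating $\cP\eta=b$ in $z$ and multiplying by $2\pd_z\eta$, we find
\[
\cP Q+\tfrac12Q_\eta^2=2Q\big(b_\eta+\zeta(\Gamma U+k_yU)+\zeta'G_y\big)-2Q(\pd_xu+\pd_yv+\pd_zw),
\]
where the last bracket is computed in the original variables. At the wall, $b=w\sqrt Q-Q_\eta/2$. Hence \eqref{pr} becomes
\begin{equation}\label{sys}
\begin{cases}
\cT Q-QQ_{\eta\eta}-2\zeta'QG_y=F_1,\\
\cT G-QG_{\eta\eta}=F_2+S,\\
Q_\eta|_{\eta=0}=2p_x/U,\qquad G|_{\eta=0}=0,
\end{cases}
\end{equation}
with
\begin{align*}
F_1&=2Qb_\eta-bQ_\eta-\tfrac12Q_\eta^2+2\zeta(\Gamma U+k_yU)Q,\\
F_2&=-(b+4\zeta Q)G_\eta+\big(2\zeta b+(6\zeta^2-2)Q-\zeta k_yU\big)G,\\
S&=Uk_t/(1+\zeta)+U^2\Gamma k .
\end{align*}
Conversely, let $W$ solve \eqref{sys}. Put $z=\int_0^\eta Q^{-1/2}$, $u=U\zeta$, $v=ku+\zeta'G$, and define $w$ by $\cP\eta=b$ with $b$ as in \eqref{defb}. The same identities show that $(u,v,w)$ solves \eqref{pr}.

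Three features of \eqref{sys} will be used: it is quadratic in $W$, the term $F_2$ contains no derivative of $Q$, and $S=0$ under (H). Also, computing the area between two graphs in two ways, we have for solutions with the same $U$
\begin{equation}\label{area}
\int_0^\infty|u-u^s|\,dz=U\int_0^\infty|z(\eta)-z^s(\eta)|\,\zeta'\,d\eta .
\end{equation}

\subsection{Energy estimate}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
Let $h$ be one of $Q-Q^s$, $G$, $G_x$, $G_y$. The second equation of \eqref{sys} shows that $G_{\eta\eta}$ is Lipschitz, so this equation may be differentiated once. By \eqref{sys} and \eqref{apriori},
\[
|\cT h-Qh_{\eta\eta}|\le C\big(\mathsf e^{1/2}+|h_\eta|+|G_{\eta\eta}|\big),\qquad hh_\eta|_{\eta=0}=0 .
\]
For $h=G_\eta$ we use instead
\[
\cT G_\eta=\pd_\eta(\cT G)+O(\mathsf e^{1/2}),\qquad\cT G=QG_{\eta\eta}+O(\mathsf e^{1/2}),\qquad\cT G|_{\eta=0}=0 .
\]
Multiply the equation for each of these five functions $h$ by $he^{-\eta}$, and integrate by parts. No term arises at the wall, and the horizontal divergence of $\cT$ is bounded. With $\mathsf d=\sum_h|h_\eta|^2\ge|G_{\eta\eta}|^2$, we get
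\[
\frac d{dt}\int_\Omega\mathsf e\,e^{-\eta}+\frac2M\int_\Omega\mathsf d\,e^{-\eta}
\le C\int_\Omega(\mathsf e+\sqrt{\mathsf e\,\mathsf d})e^{-\eta}+\int_{\pd D\times\R_+}\big((u,v)\cdot\vec n\big)_-\mathsf e\,e^{-\eta}.
\]
The inequalities of Young and Gronwall give the bound for $\mathsf e$. The $L^1$ bound follows from \eqref{area}, from $|z-z^s|\le C\int_0^\eta|Q-Q^s|$, and from $v-ku=\zeta'G$.
\end{proof}

\section{Existence of solutions with a general perturbation}

\subsection{Notations and assumptions}

We regard $\overline D$ as a subset of a large torus $\T^2$. In order to cover Section 4 as well, we add a fast variable $Y\in\R/2\pi\mathbb Z$, write $X=(x,y,Y)$, and allow two choices of time variable $\tau$ and scale $\ell$:
\[
\text{(I)}\quad\tau=t,\ \ \ell=1;\qquad\qquad\text{(II)}\quad\ell=e^\tau=t+t_1\le1 .
\]
Let $\mu$ be a constant with $0<\mu\le\ell$. Let $\varphi(x,y)$ satisfy $\Gamma\varphi=0$ in $D$, with $\varphi=0$ in case (I). Set
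\[
G=\mu g/\ell,\qquad\Phi=(Q,g),\qquad\pd_*=\sqrt\ell\,\pd_\eta,\qquad\pd_\perp=\mu\pd_y+\varphi_y\pd_Y,
\]
and, with $\mathbf a=(U,kU)$,
\begin{gather*}
\cL=\pd_\tau+\ell\zeta\,\mathbf a\cdot\nabla_{x,y}+\zeta'g\,\pd_\perp-Q\pd_*^2,\\
\cN(\Phi)=\Big(\cL Q-2\zeta'Q\pd_\perp g-\ell F_1,\ \ \cL g-(\pd_\tau\log\ell)g-\frac{\ell^2}\mu(F_2+S)\Big).
\end{gather*}
If $\cN(\Phi)=0$ and the wall conditions hold for $(x,y)\in D$, then
\begin{equation}\label{subst}
W=(Q,\mu g/\ell)\big|_{Y=\varphi/\mu}
\end{equation}
solves \eqref{sys}. We call $\mathbf a$, $\varphi_y$, $p_x/U$, $\Gamma U$, $U_y/U$ and $k_yU$ the \emph{outer coefficients}. They are extended to $\T^2$ by means of a Gevrey cut-off $\chi_D\ge0$ equal to $1$ near $\overline D$. Under (H) we put $S=0$ on $\T^2$.

\smallskip
\underline{Norms.} Let $\xi=(\xi',n)$ be dual to $((x,y),Y)$. For $N\ge1$ put
\[
|\xi|_\mu=\mu|\xi'|+|n|,\qquad\lambda(\xi)=(N+|\xi|_\mu)^{1/2},\qquad\psi=\lambda-\sqrt N .
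\]
The function $\psi$ is subadditive, and
\begin{equation}\label{psi}
|\lambda(\xi)-\lambda(\tilde\xi)|\le\psi(\xi-\tilde\xi),\qquad\psi(\xi)\le\sqrt{\mu|\xi'|}+\frac{|n|}{2\sqrt N}.
\end{equation}
Given a radius $\delta(\tau)\ge0$ and a center $\eta_0\ge0$, define at each time
\begin{align*}
\|F\|^2&=\int_0^\infty\sum_\xi e^{2\delta\lambda(\xi)}|\hat F(\xi,\eta)|^2e^{-|\eta-\eta_0|}\frac{d\eta}{\sqrt\ell},\\
|F|_0&=\sup_\eta\sum_\xi\langle\xi\rangle^2e^{\delta\psi(\xi)}|\hat F(\xi,\eta)| .
\end{align*}
Let $\pd^\alpha$ denote derivatives in $(\tau,X)$. The \emph{order} of $\pd^\alpha\pd_*^j$ is $|\alpha|+j/2$. The norms $\|F\|_r$ and $|F|_r$ are the sums of the above norms over all derivatives of order at most $r$. By \eqref{psi} and the Sobolev inequality,
\begin{equation}\label{prod}
\begin{gathered}
|FF'|_0\le C|F|_0|F'|_0,\qquad\|\lambda^\theta(FF')\|\le C|F|_0\|\lambda^\theta F'\|\quad(|\theta|\le2),\\
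|F|_r\le Ce^{-\delta\sqrt N}\sup_{\eta_0}\|F\|_{r+5},
\end{gathered}
\end{equation}
with constants independent of $N,\mu,\ell,\delta,\eta_0$.

\smallskip
\underline{The error equations.} Given $\Phi^a=(Q^a,g^a)$ and $R=(R_1,R_2)$ on $[\tau_0,\tau_1]$, we seek $\Psi=(f,h)$ such that
\begin{equation}\label{err}
\cN(\Phi^a+\Psi)=\cN(\Phi^a)-R,\qquad(f_\eta,h)|_{\eta=0}=0,\qquad\Psi|_{\tau=\tau_0}=0 .
\end{equation}
Then $\Phi=\Phi^a+\Psi$ is an exact solution wherever $R=\cN(\Phi^a)$. With $\cL$ built from $\Phi$, the equations read
\begin{equation}\label{err2}
\cL f-2\zeta'Q\pd_\perp h=I_1-R_1,\qquad\cL h=I_2-R_2 .
\end{equation}
Here $I_1$ is a polynomial in $(f,h,\pd_*f,\pd_*h)$, and $I_2$ is a polynomial in $(f,h,\pd_*h)$ only. Both have degree at most two and no constant term. Their coefficients are polynomials in $\zeta$, $(1+\zeta)^{-1}$, $\sqrt\ell$, $\mu/\ell$, the outer coefficients, and the derivatives of $\Phi^a$ of order at most one.

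\begin{assumption}\label{ass}
Let $m\ge12$. The outer coefficients and $\Phi^a$ are smooth. The function $R$ has bounded continuous derivatives up to order $m+2$, which vanish at $\tau_0$. On $[\tau_0,\tau_1]$:
\begin{enumerate}
\item[(1)] the outer coefficients and $\Phi^a$ have norm $|\cdot|_{m+1}$ at most $M$;
\item[(2)] $Q^a\ge1/M$, and $\sup_\eta\sum_\xi(e^{\delta\psi}-1)|\widehat{Q^a}|\le1/(4M)$;
\item[(3)] $\delta\,|\pd_Yg^a|_0\le M$.
\end{enumerate}
\end{assumption}

\subsection{From approximate to exact solutions}

\begin{prop}\label{prop-err}
There are $K,N_0,c_0,C>0$, depending only on $M$, $m$ and the torus, with the following property. Suppose that Assumption \ref{ass} holds, that $N\ge N_0$, and that $-\delta'\ge K(1+\ell\delta)$. Put
\[
\cR(\tau)^2=\sup_{\eta_0}\Big(\sup_{[\tau_0,\tau]}\|\lambda^{1/2}R\|_m^2+\int_{\tau_0}^\tau\|\lambda^{1/2}R\|_m^2\Big).
\]
If $\cR(\tau_1)\le c_0$, then \eqref{err} has a solution on $[\tau_0,\tau_1]$ with $Q\ge1/(2M)$ and
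\begin{equation}\label{est-err}
|\Psi(\tau)|_{m-5}\le Ce^{-\delta(\tau)\sqrt N}\cR(\tau).
\end{equation}
\end{prop}

It is essential for Section 4 that $K$ does not depend on $N$, and that no constant depends on $\mu$ or on $\tau_1-\tau_0$.

\begin{proof}[\bf Proof]
\underline{Step 1.} Truncation.

Let $\Pi$ be the projection onto the frequencies $\xi$ in a large ball. We apply $\Pi$ to \eqref{err2} and seek $\Psi=\Pi\Psi$. This is a finite quasilinear system in the single space variable $\eta$. Its principal part has two diagonal blocks $\Pi Q\Pi\,\pd_*^2$, with a Neumann and a Dirichlet condition respectively, and $\Pi Q\Pi$ is symmetric and positive. By the Schauder theory of parabolic systems \cite[Chapter VII]{LSU}, it has a local solution with bounded H\"older continuous derivatives up to order $m+1$. The solution continues as long as
\begin{equation}\label{boot}
\sup_{\eta_0}\|\Psi\|_m\le c_1,
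\end{equation}
where $c_1=c_1(M,m)$ is small. We show that \eqref{boot} implies $\sup_{\eta_0}\|\Psi(\tau)\|_m\le C\cR(\tau)$, uniformly in $\Pi$. For small $c_0$, the proposition then follows from a continuity argument, \eqref{prod} and the Arzel\`a--Ascoli theorem. We only test against functions in the range of $\Pi$, so $\Pi$ drops out of all estimates.

\smallskip
\underline{Step 2.} Coercivity and transport terms.

Let $A=\lambda^\theta e^{\delta\lambda}$ with $0\le\theta\le1$, and let $\varrho=|\log A(\xi)-\log A(\tilde\xi)|$. Then $|A(\xi)-A(\tilde\xi)|\le(e^\varrho-1)A(\tilde\xi)$, and
\begin{equation}\label{symb}
e^\varrho\le e^{\delta\psi(\xi-\tilde\xi)}\Big(1+\frac{|\xi-\tilde\xi|_\mu}N\Big)^{1/2},\qquad
\varrho\le\frac{(1+\delta)|\xi-\tilde\xi|_\mu}{\lambda(\xi)+\lambda(\tilde\xi)}.
\end{equation}
By the first bound, Assumption \ref{ass} and \eqref{boot}, the operator $[A,Q]A^{-1}$ has norm at most $1/(4M)+C/N+Cc_1$ on $L^2_X$. So, for $N_0$ large and $c_1$ small, at each $(\tau,\eta)$ we have
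\begin{equation}\label{coer}
\langle A(QF),AF\rangle_{L^2_X}\ge\frac1{2M}\|AF\|_{L^2_X}^2 .
\end{equation}

Next use $e^\varrho-1\le\varrho e^\varrho$, both bounds in \eqref{symb}, and
\[
\frac{\lambda(\tilde\xi)^2}{\lambda(\xi)+\lambda(\tilde\xi)}\le C\langle\xi-\tilde\xi\rangle^{1/4}\lambda(\xi)^{1/2}\lambda(\tilde\xi)^{1/2}.
\]
If $\mathfrak d$ is $\mu\pd_y$ or $\pd_Y$, its symbol is at most $\lambda^2$ in modulus. Thus, for any coefficient $a$,
\[
|\langle[A,a]\mathfrak dF,AF\rangle_{L^2_X}|\le C(1+\delta)\big(\mu|a|_0+|\pd_Ya|_0\big)\|\lambda^{1/2}AF\|_{L^2_X}^2 .
\]
We take $a=\zeta'g$ and $a=\zeta'\varphi_yg$. The factor in front is then at most $C(1+\ell\delta)$, by $\mu\le\ell$, Assumption \ref{ass}(3), and $\delta|\pd_Yh|_0\le C\delta e^{-\delta}$.

The field $\mathbf a$ does not depend on $Y$. In its commutator we therefore have $|\xi-\tilde\xi|_\mu|\tilde\xi'|\le|\xi-\tilde\xi|\lambda(\tilde\xi)^2$, and the same argument gives the factor $C\ell(1+\delta)$. The terms without commutator are integrated by parts. Altogether,
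\begin{equation}\label{transp}
\big|\langle A(\ell\zeta\,\mathbf a\cdot\nabla_{x,y}+\zeta'g\pd_\perp)F,AF\rangle_{L^2_X}\big|\le C(1+\ell\delta)\|\lambda^{1/2}AF\|_{L^2_X}^2 .
\end{equation}

\smallskip
\underline{Step 3.} Estimates of normal derivatives.

We claim that, for $\theta\in\{0,1/2\}$,
\begin{equation}\label{normal}
\|\lambda^\theta\Psi\|_m\le C\sum_{|\alpha|\le m}\|\lambda^\theta\pd^\alpha\Psi\|+C\|\lambda^\theta R\|_m .
\end{equation}
Apply $\pd^\alpha\pd_*^j$, of order at most $m-1$, to \eqref{err2}, and note that $[\pd_\tau,\pd_*]$ is $0$ or $\pd_*/2$. This expresses $Q\pd^\alpha\pd_*^{j+2}\Psi$ through $R$ and terms of two kinds.

The linear terms contain one derivative $\pd^\beta\pd_*^i\Psi$ of order at most $m$, where either $i\le j+1$, or $i=j+2$ and $|\beta|<|\alpha|$. In the quadratic terms both factors have order at most $m$, and one has order at most $m-5$. By \eqref{prod}, these contribute at most $Cc_1\|\lambda^\theta\Psi\|_m$.

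Now use \eqref{coer} with $F=\pd^\alpha\pd_*^{j+2}\Psi$, and argue by induction on $j$ and, for fixed $j$, on $|\alpha|$. For $j=0$, the terms with $i=1$ have $|\beta|\le|\alpha|$ and are handled by $\|\pd_*F\|\le\ep\|\pd_*^2F\|+C_\ep\|F\|$. Absorbing the quadratic terms gives \eqref{normal}.

\smallskip
\underline{Step 4.} Estimates of tangential derivatives.

Set
\[
\cE^2=\sum_{|\alpha|\le m}\big(\|\pd^\alpha f\|^2+\|\lambda\pd^\alpha h\|^2\big).
\]
Define $\cG^2$ and $\cD^2$ by inserting, in each term, an additional $\lambda^{1/2}$ and an additional $\pd_*$ respectively. For $|\alpha|\le m$ we claim that
\begin{equation}\label{source}
\|\lambda^{-1/2}\cL\pd^\alpha f\|+\|\lambda^{1/2}\cL\pd^\alpha h\|\le C\big(\cG+\cD+\|\lambda^{1/2}R\|_m\big),
\end{equation}
with $\Pi$ understood on the left. Indeed, differentiate \eqref{err2}. In each quadratic term, one factor has order at most $(m+1)/2\le m-5$, and we treat it as a coefficient by \eqref{prod}. If the remaining factor has order at most $m$, the term is bounded by $C\|\lambda^{1/2}\Psi\|_m$, and \eqref{normal} applies.

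Only two types of factors have higher order, both with $|\beta|=m$. The first is $\pd_*\pd^\beta\Psi$ in the equation for $f$, and $\pd_*\pd^\beta h$ in the equation for $h$. These are bounded by $C\cD$; here it matters that $I_2$ does not contain $\pd_*f$. The second is $\pd_\perp\pd^\beta h$ in the equation for $f$, and
\[
\|\lambda^{-1/2}\pd_\perp\pd^\beta h\|\le C\|\lambda^{3/2}\pd^\beta h\|\le C\cG .
\]
This proves \eqref{source}.

Now test the equations for $\pd^\alpha f$ and $\pd^\alpha h$ against $\pd^\alpha f$ and $\lambda^2\pd^\alpha h$, in the scalar product of $\|\cdot\|$. Integration by parts in $\eta$ gives no wall terms. The logarithmic derivatives of the weight $\ell^{-1/2}e^{-|\eta-\eta_0|}$ with respect to $\pd_\tau$ and $\pd_*$ are bounded. By \eqref{coer}, \eqref{transp}, \eqref{source} and $\cE\le\cG$,
\[
\frac12\frac d{d\tau}\cE^2-\delta'\cG^2+\frac1{2M}\cD^2\le C(1+\ell\delta)\cG^2+C\cG\big(\cD+\|\lambda^{1/2}R\|_m\big).
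\]
For $K$ large this yields $\frac d{d\tau}\cE^2\le\|\lambda^{1/2}R\|_m^2$. We have $\cE(\tau_0)=0$, because the derivatives of $R$ vanish at $\tau_0$. Hence $\cE\le\cR$, and \eqref{normal} with $\theta=0$ completes the proof.
\end{proof}

\subsection{Localization and smoothing}

The first lemma controls the solution near the lateral boundary.

\begin{lemma}\label{lem-loc}
Let $\Psi$ be given by Proposition \ref{prop-err}. Let $\Theta(\tau,x,y)\ge0$ be Lipschitz, with
\begin{equation}\label{Theta}
\pd_\tau\Theta+\ell\zeta\,\mathbf a\cdot\nabla_{x,y}\Theta+\mu\zeta'g\,\pd_y\Theta\le0,
\end{equation}
and assume that $g^a=R_2=0$ on $\{\Theta>0\}$. Then $h=0$ on this set, and for all $\eta_0$,
\[
\int\Theta f^2e^{-|\eta-\eta_0|}\,dX\,d\eta\le Ce^{C(\tau-\tau_0)}\|\Theta\|_{L^\infty}\sup_{\{\Theta>0\}}|R_1|^2 .
\]
\end{lemma}

\begin{proof}[\bf Proof]
On $\{\Theta>0\}$ every monomial of $I_2$ contains $h$ or $\pd_*h$, so $|\cL h|\le C(|h|+|\pd_*h|)$. Multiply by $\Theta he^{-|\eta-\eta_0|}$ and integrate. By \eqref{Theta} and Gronwall's inequality, $\Theta h^2=0$. On the same set we then have $|\cL f|\le C(|f|+|\pd_*f|+|R_1|)$, and we repeat the argument for $f$.
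\end{proof}

Now let the outer flow be Gevrey and satisfy (H), and let $Q^s$ be merely smooth. We extend the outer coefficients smoothly to small negative times, within their Gevrey class. Put $\Phi^w=(Q^w,0)$, where $Q^w=2\eta e^{-\eta}p_x/U$. Extend $Q^s-Q^w$ by a linear extension operator in $(t,x,y)$, and join it to a large constant by a cut-off in $(x,y)$. In this way $\Phi^s=(Q^s,0)$ is defined over $\T^2$ and for small negative times. It is smooth, it satisfies the wall conditions, and $\inf Q^s>0$.

Fix a small $d>0$. Let $\chi$ be a Gevrey function on $\R^2$, equal to $1$ near $0$ and supported in the disc of radius $d$. Let $\jmath$ be a real function whose Fourier transform lies in $C_c^\infty$ and equals $1$ near $0$. Denote by $J$ the convolution in $(x,y)$ with $\chi(\cdot)\mu^{-1/2}\jmath(\mu^{-1/4}\cdot)$. Then:
\begin{itemize}
\item $J$ enlarges supports by at most $d$;
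\item $JF-F=O(\mu^\infty)$ with all derivatives, if $F$ stays bounded with all derivatives;
\item for small $\mu$, the symbol of $J$ is bounded by $C\exp(-\mu^{1/4}|\xi'|^{1/2})$.
\end{itemize}
The last bound holds because the symbol is bounded, and is $O(e^{-c|\xi'|^{1/2}})$ for $|\xi'|\ge C\mu^{-1/4}$.

From now on in this subsection, $N$ is fixed, $\mu\to0$, and $\delta\le C\log(1/\mu)$. If $F$ is a trigonometric polynomial of degree $j$ in $Y$, then \eqref{psi} gives
\begin{equation}\label{Jbound}
|JF|_r\le C_re^{\delta j/(2\sqrt N)}\sum_{|\alpha|+i/2\le r+6}\|\pd^\alpha\pd_*^iF\|_{L^\infty},
\end{equation}
with $C_r$ independent of $N$ and $\delta$. Likewise,
\begin{equation}\label{Jsmall}
\sup_{\tau,\eta}\sum_\xi(e^{\delta\psi}-1)|\widehat{JQ^s}|\le C\sqrt\mu\,\sup\delta\longrightarrow0 .
\end{equation}
Since $\delta\sqrt\mu\to0$, the norms $|\cdot|_r$ of the outer coefficients also have bounds independent of $N$ and $\delta$, once $\mu$ is small.

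\begin{lemma}\label{lem-smooth}
Suppose that $t\ge-\mu^c$ on $[\tau_0,\tau_1]$, for a fixed $c>0$. Let $\Phi^\flat=(Q^\flat,g^\flat)$ satisfy the wall conditions and be a trigonometric polynomial in $Y$. Assume that its degree and each derivative $\pd^\alpha\pd_*^j\Phi^\flat$ are bounded uniformly in $\mu$. Put
\[
R^\flat=\cN(\Phi^\flat)-\cN(\Phi^s),\qquad\Phi^a=J\Phi^\flat+(1-J)\Phi^w .
\]
Then $\Phi^a$ satisfies the wall conditions, and $\Phi^a-\Phi^\flat=O(\mu^\infty)$ with all derivatives. Moreover, there is $R'$ such that
\[
\cN(\Phi^a)=JR^\flat+R'\quad\text{for }(x,y)\in\overline D,\qquad|R'|_r+|(1-J)\Phi^w|_r=O(\mu^\infty)
\]
for every $r$. The functions $g^a$, $JR_2^\flat$ and $R_2'$ vanish at horizontal distance larger than $d$ from the support of $g^\flat$.
\end{lemma}

\begin{proof}[\bf Proof]
The first two assertions follow from the properties of $J$. Let $\chi_\mu$ be the indicator function of the $\mu^{1/4}$-neighborhood of $D$, convolved with a Gevrey mollifier supported in a disc of radius $\mu^{1/4}$. Set
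\[
R'=\chi_\mu\big(\cN(\Phi^a)-JR^\flat\big)=\chi_\mu\big(\cN(\Phi^s)+O(\mu^\infty)\big).
\]
The function $\ell^{-1}\cN(\Phi^s)$ is a fixed smooth function of $(t,x,y,\eta)$. It vanishes with all its derivatives for $t\ge0$ and $(x,y)\in\overline D$. Hence $R'=O(\mu^\infty)$ with all derivatives.

On the other hand, $|\hat\chi_\mu|\le C\exp(-c\mu^{1/8}|\xi'|^{1/2})$. By \eqref{prod} and \eqref{Jbound}, the norms $|R'|_r$ computed with $2\delta$ in place of $\delta$ are at most $\mu^{-C_r}$. The Cauchy--Schwarz inequality in $\xi$ now gives $|R'|_r=O(\mu^\infty)$. The same argument applies to $(1-J)\Phi^w$. The last assertion holds because every term in the second component of $\cN$ contains $g$ or one of its derivatives.
\end{proof}

To pass from one norm to the other we use
\begin{equation}\label{convert}
\|\lambda^{1/2}F\|_m\le C_N\ell^{-1/4}e^{\delta\sqrt N}|F|_m .
\end{equation}
We also fix a smooth function $\vartheta$ with $\vartheta=0$ on $(-\infty,1/4]$ and $\vartheta=1$ on $[1/2,\infty)$.

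\subsection{Solutions on the whole time interval}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
We work in case (I), where nothing depends on $Y$. Let $m=s+12$. Choose $M$ larger than twice the bounds that $1/Q^s$, $Q^s$, $JQ^s$ and the outer coefficients obey in Assumption \ref{ass} as $\mu\to0$. Take $K$ and $N=N_0$ from Proposition \ref{prop-err}, and $\delta(t)=e^{K(T-t)}-1$.

\smallskip
\underline{Step 1.} Part (1).

Extend $Q^s$ to $\T^2$ by joining it to a positive constant with a Gevrey cut-off. Let $W_j$ be the value of $\pd_t^jW$ at $t=0$ computed from the perturbed system \eqref{sys}, and put
\begin{equation}\label{taylor}
W^\flat=W^s+\sum_{j\le m+3}\frac{t^j}{j!}\big(W_j-\pd_t^jW^s|_{t=0}\big)+\big(\eta e^{-\eta}\varpi,0\big).
\end{equation}
Here $\varpi$ is $2\tilde p_x/\tilde U-2p_x/U$ minus its Taylor polynomial of degree $m+3$ at $t=0$. By compatibility, $W^\flat$ satisfies the perturbed wall conditions over $D$.

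Both $W^\flat-W^s$ and the residual of $W^\flat$ over $D$ vanish outside $E$, and we extend them by zero. If $r$ is large, both are $O(\ep)$ in $[\cdot]_{\rho',2m+4}$ for some $\rho'>0$ depending on $\rho$ and $W^s$. The residual is also $O(t^{m+3})$.

Let $\Phi^a=(Q^\flat,G^\flat/\mu)$. Let $R=\cN(\Phi^a)$ over $D$ and $R=0$ elsewhere, where $\cN$ is built from the perturbed outer flow. Since $\delta\psi\le\delta(0)\sqrt{\mu|\xi'|}$, we can fix $\mu$ so small, and then $\ep_0$ so small, that Assumption \ref{ass} holds and $\cR(T)\le C\ep/\mu\le c_0$. Proposition \ref{prop-err} gives a solution with initial value $W_0$ and $\|W-W^s\|_{C^s}\le C\ep$.

\smallskip
\underline{Step 2.} Part (2).

Take $\mu=\ep^{1-\theta}$ and the time interval $[-\mu,T]$. Define $W^\flat$ by \eqref{taylor} with $\varpi=0$, and apply Lemma \ref{lem-smooth} to $\Phi^\flat=(Q^\flat,G^\flat/\mu)$. Both $\Phi^\flat-\Phi^s$ and $R^\flat$ are $O(\ep^\theta)$ with all derivatives, and $R^\flat=O(t^{m+3})$. Let
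\[
R=\mathbf 1_{t>0}JR^\flat+\vartheta(1+t/\mu)R' .
\]
Then $R=\cN(\Phi^a)$ over $D$ for $t\ge0$. By \eqref{Jbound} and \eqref{Jsmall}, Assumption \ref{ass} holds for small $\ep$. By \eqref{convert}, $\cR(T)=O(\ep^\theta)$ and $\cR(0)=O(\ep^\infty)$. So \eqref{est-err} gives the bounds on $W^\ep$ and on its initial value.

\smallskip
\underline{Step 3.} The inflow boundary.

Let $D$ be convex, and let $E'\subset D$ be a compact set containing the $d$-neighborhood of $E$. Choose $0\le\upsilon_0\in C_c^\infty(D)$ with $\upsilon_0>0$ on $E'$. Let $\mathcal X_\varsigma$ be the flow of $\mathbf e=\chi_D(1,k)$.

By (H), the orbits in $D$ are straight. By convexity, those starting in $\operatorname{supp}\upsilon_0$ leave $D$ at points where $(1,k)\cdot\vec n\ge c>0$. We may assume that $\chi_D$ was chosen at the outset with support so close to $\overline D$ that these orbits then stay near their exit points. For $\Lambda$ large, the function
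\[
\upsilon=\int_0^\infty e^{-\Lambda\varsigma}\,\upsilon_0\circ\mathcal X_{-\varsigma}\,d\varsigma
\]
is $C^1$. It vanishes near $\overline{\gamma_-}$, it is at least some $c'>0$ on $E'$, and $\mathbf e\cdot\nabla_{x,y}\upsilon=\upsilon_0-\Lambda\upsilon\ge-\Lambda\upsilon$.

Put $\Theta=(c'e^{-\Lambda'(t+1)}-\upsilon)_+$ with $\Lambda'=1+\Lambda\sup U$. Then $\Theta=0$ on $E'$, and \eqref{Theta} holds because $\mu g=G$ is small. In part (1), Lemma \ref{lem-loc} gives $\Psi=0$ near $\overline{\gamma_-}$. In part (2), it gives $h=0$ there, and $f=O(\ep^\infty)$ in $L^2$ on every unit interval in $\eta$. Interpolation with \eqref{est-err} yields $f=O(\ep^\infty)$ in $C^s$ near $\overline{\gamma_-}$.
\end{proof}

\section{Nonlinear instability with a general perturbation}

We now work in case (II), with
\[
\ell=t+t_1,\qquad\mu=t_1^q,\qquad q=s+2,\qquad t_1\to0 .
\]
Fix $(x_0,y_0)\in D$ and put $\varphi=y-(x-x_0)k$. By (H), $\Gamma\varphi=0$ in $D$. Moreover $\varphi_y\ge1/2$ on a small disc $B\Subset D$ around $(x_0,y_0)$. Take $\chi_0,\chi_1\in C_c^\infty(B)$ with $\chi_0\not\equiv0$ and $\chi_1=1$ on $\operatorname{supp}\chi_0$. Introduce
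\[
Q_0(x,y)=Q^s(-t_1,x,y,0),\qquad Z=\frac\eta{\sqrt{\ell Q_0}},\qquad V(Z)=Ze^{-Z^2/4}.
\]

Given $\sigma>0$ and integers $j,l\ge0$, let $\cS_{j,l}$ be the class of real, scalar or vector valued functions $\Xi(\tau,x,y,Y,Z)$, defined for $0<\ell\le\min(1,T)$, such that:
\begin{itemize}
\item $\Xi$ is a trigonometric polynomial in $Y$ of degree at most $j$;
\item $\Xi$ is supported over $\operatorname{supp}\chi_1$, and over $\operatorname{supp}\chi_0$ if $j\ge1$;
\item with $\gamma=j\sigma+l/2$, for all derivatives $\pd^\beta$ in $(\tau,x,y,Y,Z)$ and all $i$,
\begin{equation}\label{class}
|\pd^\beta(e^{Z^2/8}\Xi)|\le C_{\beta,i}\,\ell^\gamma\langle Z\rangle^{-i}\qquad\text{uniformly in }t_1 .
\end{equation}
\end{itemize}
In the variables $(\tau,X,\eta)$, all derivatives $\pd^\alpha\pd_*^i\Xi$ are then $O(\ell^\gamma)$. The following proposition is proved in Section 5.

\begin{prop}\label{prop-app}
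There are $\kappa>0$, $\omega\in\mathbb C$ with $\sigma=\re\omega\ge qs+2$, a profile $\Xi_*=(f_*,h_*)(Z)$ with $f_*\not\equiv0$, and functions $\Xi_{j,l}=(\sff_{j,l},\sg_{j,l})\in\cS_{j,l}$ such that
\[
\Xi_{0,0}=(0,\chi_1V),\qquad\Xi_{1,0}=2\chi_0\re(\ell^\omega e^{iY}\Xi_*),\qquad\sff_{0,l}\in\cS_{0,2q-1}.
\]
For every $P>\sigma$, the function
\[
\Phi^\flat=\Phi^s+\sum_{j\sigma+l/2<P}\big(Q_0\sff_{j,l},\ \kappa\varphi_y^{-1}\sg_{j,l}\big)
\]
satisfies the wall conditions. For $\ell\ge t_1/2$, the residual $R^\flat=\cN(\Phi^\flat)-\cN(\Phi^s)$ is a finite sum of elements of classes $\cS_{j,l}$ with $j\sigma+l/2\ge P$.
\end{prop}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
The constants are chosen in the order $\kappa,M,K,N,P,t_0$, and finally $t_1\to0$.

\smallskip
\underline{Step 1.} Exact solutions.

Let $m=s+12$ and $d<\operatorname{dist}(B,\pd D)/4$. The function $\Phi^s$ and the term $\Xi_{0,0}$ do not depend on $Y$. By \eqref{Jbound}, their contribution to $|J\Phi^\flat|_{m+1}$ has a bound that is independent of $K,N,P$ when $t_1$ is small. Let $M\ge2$ exceed twice this bound, and twice the bounds for $1/Q^s$ and the outer coefficients. Take $K,N_0$ from Proposition \ref{prop-err}. Choose
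\[
N\ge\max(N_0,K^2)\ \text{ with }\ 2K\sqrt N\ge\sigma+1,\qquad P=4K\sqrt N+3,\qquad\delta=2K\log\frac1\ell .
\]
We work on $t_1/2\le\ell\le t_0+t_1$. There $\delta\le C\log(1/\mu)$, and $-\delta'=2K\ge K(1+\ell\delta)$ if $t_0$ is small.

Since $e^{\delta j/(2\sqrt N)}\le\ell^{-j}$ and $\sigma\ge2$, \eqref{Jbound} gives
\begin{equation}\label{half}
|J\Xi|_{m+1}\le C\ell^{(j\sigma+l/2)/2}\qquad\text{for }\Xi\in\cS_{j,l}.
\end{equation}
Let $\Phi^a$ and $R'$ be given by Lemma \ref{lem-smooth}. By \eqref{half}, the terms with $(j,l)\ne(0,0)$ contribute $O(\ell^{1/4})$ to $|\Phi^a|_{m+1}$, and only these terms depend on $Y$. Together with \eqref{Jsmall}, this proves (1)--(3) of Assumption \ref{ass} for small $t_0$ and $t_1$.

Put $R=\vartheta(\ell/2t_1)(JR^\flat+R')$. It vanishes to infinite order at $\ell=t_1/2$, and it equals $\cN(\Phi^a)$ over $D$ for $t\ge0$. By \eqref{convert} and \eqref{half},
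\[
\|\lambda^{1/2}R\|_m\le C\ell^{P/2-2K\sqrt N-1/4}+O(\mu^\infty)\le C\ell .
\]
As $d\tau=d\ell/\ell$, we get $\cR\le C(t_0+t_1)\le c_0$ for small $t_0$ and $t_1\le t_0$. Proposition \ref{prop-err} provides $\Psi$ with
\begin{equation}\label{small}
|\Psi|_{m-5}\le C\ell^{2K\sqrt N}\le C\ell^{\sigma+1}.
\end{equation}
Through \eqref{subst}, $\Phi=\Phi^a+\Psi$ defines a solution $W\in C^s$ of \eqref{sys} on $[0,t_0]$, and $t_0$ does not depend on $t_1$. The solutions $W^i$ are obtained from any sequence $t_1\to0$.

\smallskip
\underline{Step 2.} Data and uniform bounds.

At $t=0$ we have $\ell=t_1$. Consider derivatives of $W-W^s$ of order at most $s$ in $(t,x,y,\eta)$. The terms with $j=0$ contribute $O(t_1^{q-1-s})=O(t_1)$, because $\sff_{0,l}\in\cS_{0,2q-1}$ and $G=\mu g/\ell$. The terms with $j\ge1$ and $\Psi$ contribute $O(t_1^\sigma\mu^{-s})=O(t_1^2)$. Finally, $\Phi^a-\Phi^\flat=O(\mu^\infty)$.

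For the lateral boundary, apply Lemma \ref{lem-loc} with
\[
\Theta=\big(\operatorname{dist}((x,y),B)-d-(1+\sup|\mathbf a|)\ell\big)_+ .
\]
Condition \eqref{Theta} holds since $\mu|g|\le\ell$. On $\{\Theta>0\}$ we have $g^a=R_2=0$ and $R_1=O(\mu^\infty)$, while $e^{\tau-\tau_0}\le2/\mu$. For small $t_0$, $\Theta$ is bounded below on a fixed neighborhood of $\pd D$. There $h=0$, and $f=O(\mu^\infty)$ in $C^s$ by interpolation with \eqref{small}. This proves (1).

Assertion (3) follows from the form of $\Phi^\flat$, from \eqref{small} and from $\Gamma\varphi=0$. In particular $\nabla G=O(\mu\ell^{-3/2}+\ell^{-1}|\pd_Yg|)$, and $\pd_Yg=O(\ell^\sigma)$.

\smallskip
\underline{Step 3.} The lower bound.

Choose a disc $B'\subset B$ and an interval $[Z_1,Z_2]$ on which $|\chi_0|$ and $|\int_0^Zf_*|$, respectively, have positive lower bounds. For $Z\le Z_2$, before $Y$ is replaced by $\varphi/\mu$,
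\[
Q/Q_0=\overline Q+2\chi_0\re(\ell^\omega e^{iY}f_*)+O(\ell^{\sigma+1/2}),
\]
where $\overline Q=1+O(\ell^{1/2})$ does not depend on $Y$. Thus the coefficient of $e^{iY}$ in the height $z=\sqrt\ell\int_0^Z(Q/Q_0)^{-1/2}$ is
\[
-\frac12\chi_0\,\ell^{\omega+1/2}\int_0^Zf_*+O(\ell^{\sigma+1}).
\]
The height $z^s$ does not depend on $Y$. So, if $t_0$ is small, the mean of $|z-z^s|$ in $Y$ is at least $c\ell^{\sigma+1/2}$ for $(x,y)\in B'$ and $Z_1\le Z\le Z_2$. These values of $Z$ form an interval in $\eta$ of length at least $c\sqrt\ell$, contained in $[0,1]$.

For $\eta\le1$, the function $|z-z^s|$ is Lipschitz in $X$, uniformly in $t_1$. Since $\varphi_y\ge1/2$, its integral over $B'$ at $Y=\varphi/\mu$ differs from the integral of its mean in $Y$ by $o(1)$ as $\mu\to0$. By \eqref{area},
\[
\|u(t)-u^s(t)\|_{L^1(\Omega)}\ge c(t+t_1)^{\sigma+1}-o(1),
\]
which proves (2).
\end{proof}

\section{Construction of approximate solutions}

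\subsection{The self-similar system}

We first replace the constant $\mu$ in $\cN$ by $\mu\vartheta(\ell/t_1)$. This changes nothing for $\ell\ge t_1/2$. The new coefficient is $O(\ell^q)$ with all its $\tau$-derivatives, uniformly in $t_1$, on the whole range $\ell>0$.

Substitute $\Phi=\Phi^s+(Q_0\sff,\kappa\varphi_y^{-1}\sg)$, where $\Xi=(\sff,\sg)$ is a function of $(\tau,x,y,Y,Z)$ supported over $B$. Divide the two components of $\cN(\Phi)-\cN(\Phi^s)$ by $Q_0$ and $\kappa\varphi_y^{-1}$. The result is $\cM(\Xi)+\cB(\Xi)$, where
\begin{equation}\label{model}
\cM(\Xi)=\begin{pmatrix}
\sff_\tau-\frac Z2\sff_Z+\kappa\sg\sff_Y-(1+\sff)\sff_{ZZ}+\frac12\sff_Z^2-2\kappa(1+\sff)\sg_Y\\[1mm]
\sg_\tau-\frac Z2\sg_Z-\sg+\kappa\sg\sg_Y-(1+\sff)\sg_{ZZ}
\end{pmatrix}.
\end{equation}
The remainder $\cB$ is a sum of linear and quadratic differential expressions in $\Xi$, with coefficients independent of $Y$. It has two further properties.
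\begin{enumerate}
\item[(B1)] Every derivative of every coefficient is bounded by $\ell^{1/2}$ times a polynomial in $Z$, uniformly in $t_1$.
\item[(B2)] In the first component, a term that contains $\sg$ but no $Y$-derivative obeys this bound with $\ell^{q-1/2}$ in place of $\ell^{1/2}$.
\end{enumerate}
Indeed, each coefficient contains one of the factors $\sqrt\ell$, $\zeta'-1$, $Q^s-Q_0$, $\pd_*Q^s$, $\pd_*^2Q^s$, $\mu$ or $\mu/\sqrt\ell$. The terms in (B2) come from $\mu\pd_y$ or from the last term of \eqref{defb}, so they contain $\mu$ or $\mu/\sqrt\ell$.

Let $\sH=-\pd_Z^2-\frac Z2\pd_Z$. Since $\sH V=V$, we have $\cM(0,\chi_1V)=0$. Where $\chi_1=1$, the linearization of $\cM$ at this state acts on the mode $e^{inY}$ as $\pd_\tau-L_{n\kappa}$, with
\[
L_\kappa\begin{pmatrix}f\\h\end{pmatrix}=\begin{pmatrix}-\sH f-i\kappa Vf+2i\kappa h\\ (1-\sH)h-i\kappa Vh+V''f\end{pmatrix},\qquad f'(0)=h(0)=0 .
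\]
We work in $L^2(\R_+,e^{Z^2/4}dZ)$. Multiplication by $e^{Z^2/8}$ preserves the boundary conditions and turns $\sH$ into $-\pd_Z^2+Z^2/16+1/4$. So $\sH$ is self-adjoint with compact resolvent. Its least eigenvalue is $1/2$ for the Neumann condition and $1$ for the Dirichlet condition.

The other terms of $L_\kappa$ are bounded and affine in $\kappa$. Hence, for $\tau>0$, $e^{\tau L_\kappa}$ is compact and is an entire function of $\kappa\in\mathbb C$. The growth bound of this semigroup equals
\[
\sigma(\kappa)=\sup\{\re\omega:\ \omega\text{ is an eigenvalue of }L_\kappa\},
\]
which is also the logarithm of the spectral radius of $e^{L_\kappa}$. The supremum is attained when it is finite. Note that $\sigma(0)=0$, and that $\sigma(-\kappa)=\sigma(\kappa)$ for real $\kappa$.

\subsection{Unstable eigenvalues}

\begin{lemma}\label{lem-spec}
For every $\sigma_0>0$ there is $\kappa>0$ such that $\sigma(\kappa)\ge\sigma_0$, and $\sigma(n\kappa)<n\sigma(\kappa)$ for all integers $n\ge2$.
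\end{lemma}

\begin{proof}[\bf Proof]
We find an eigenvalue for imaginary $\kappa$, where the problem is almost self-adjoint, and pass to real $\kappa$ by the maximum principle. Let $V_0=V(Z_0)$, with $Z_0=\sqrt2$, be the maximum of $V$. Then $V''(Z_0)=-V_0$.

\smallskip
\underline{Step 1.} An upper bound.

In the norm $(\|f\|^2+(1+|\kappa|)\|h\|^2)^{1/2}$, where $\|\cdot\|$ now denotes the Gaussian weighted $L^2$ norm, the off-diagonal part of $L_\kappa$ has size $O((1+|\kappa|)^{1/2})$. Therefore
\begin{equation}\label{upper}
\sigma(\kappa)\le V_0\im\kappa+C(1+|\kappa|)^{1/2}\qquad\text{for }\im\kappa\ge0 .
\end{equation}

\smallskip
\underline{Step 2.} The imaginary axis.

Let $\kappa=i\nu$ with $\nu\to+\infty$, and put $\beta=(2\nu V_0)^{1/2}$. The substitution $h=-\beta\tilde h/(2\nu)$ turns $L_{i\nu}-\nu V_0$ into $\mathsf S+\mathsf B$, where
\[
\mathsf S=-\sH-\nu(V_0-V)+\beta\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
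\mathsf B\begin{pmatrix}f\\\tilde h\end{pmatrix}=\begin{pmatrix}0\\\tilde h-\beta(1+V''/V_0)f\end{pmatrix}.
\]

With either boundary condition, the $j$-th eigenvalue of the scalar operator $\sH+\nu(V_0-V)$ is $(j+\frac12)\beta+o(\beta)$, for each fixed $j\ge0$. This is the usual harmonic approximation, obtained by Dirichlet--Neumann bracketing at $|Z-Z_0|=\nu^{-1/5}$. Outside this interval the potential is at least $c\nu^{3/5}\gg\beta$. Inside, it equals $\beta^2(Z-Z_0)^2/4+O(\nu^{2/5})$.

The form domain of the self-adjoint operator $\mathsf S$ lies between those for two Dirichlet conditions and for two Neumann conditions. In each of these two cases, the unknowns $f\pm\tilde h$ decouple. By the min-max principle, $\mathsf S$ has a simple eigenvalue $\beta/2+o(\beta)$, and the rest of its spectrum lies below $-\beta/2+o(\beta)$.

Let $|\omega-\beta/2|=\beta/4$ and $\Xi=(\mathsf S-\omega)^{-1}F$. Then $\|\Xi\|\le C\|F\|/\beta$, and testing the equation against $\Xi$ gives
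\[
\langle\nu(V_0-V)\Xi,\Xi\rangle\le\|F\|\|\Xi\|+C\beta\|\Xi\|^2\le C\|F\|^2/\beta .
\]
Moreover,
\[
\beta^2(1+V''/V_0)^2\le C\nu\min\big((Z-Z_0)^2,1\big)\le C\nu(V_0-V).
\]
Hence $\|\mathsf B(\mathsf S-\omega)^{-1}\|\le C\beta^{-1/2}<1$. The circle thus lies in the resolvent set of $\mathsf S+\varsigma\mathsf B$ for all $0\le\varsigma\le1$, and the corresponding Riesz projection keeps rank one. It follows that
\begin{equation}\label{lower}
\sigma(i\nu)-\nu V_0\ge\beta/4\longrightarrow+\infty .
\end{equation}

\smallskip
\underline{Step 3.} The real axis.

Vesentini's theorem \cite{Ves} states that the logarithm of the spectral radius of a holomorphic function with values in a Banach algebra is subharmonic. So $\sigma$ is subharmonic on $\mathbb C$. Suppose that $\sigma\le C_1$ on $\R$. For $\ep>0$, the function
\[
\sigma(\kappa)-V_0\im\kappa-\ep\re(1-i\kappa)^{3/4}
\]
is subharmonic near the closed upper half plane and is at most $C_1$ on $\R$. By \eqref{upper}, it tends to $-\infty$ at infinity in this half plane. So it is at most $C_1$ there. Letting $\ep\to0$ contradicts \eqref{lower}.

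Thus there is $\kappa_0>0$ with $\sigma(\kappa_0)\ge\sigma_0$. By \eqref{upper}, $\limsup_{n\to\infty}\sigma(n\kappa_0)/n\le0$. So there is a largest integer $n_0\ge1$ at which $\sigma(n\kappa_0)/n$ is maximal. The number $\kappa=n_0\kappa_0$ has both required properties.
\end{proof}

\subsection{Construction of the higher order terms}

\begin{lemma}\label{lem-solve}
Let $\kappa\in\R$ and $\gamma>\sigma(\kappa)$. If $F(\tau,x,y,Z)$ satisfies \eqref{class}, then
\[
\Xi(\tau)=\int_0^\infty e^{\varsigma L_\kappa}F(\tau-\varsigma)\,d\varsigma
\]
satisfies \eqref{class}, the equation $(\pd_\tau-L_\kappa)\Xi=F$ and the boundary conditions. For $\gamma>0$, the same holds with $L_\kappa$ replaced by either diagonal entry of $L_0$.
\end{lemma}

\begin{proof}[\bf Proof]
Since $\gamma$ exceeds the growth bound, all derivatives of $\Xi$ in $(\tau,x,y)$ are $O(e^{\gamma\tau})$ in the weighted $L^2$ space. They lie in the domain of $L_\kappa$ and solve the differentiated equations. These equations express $\sH\Xi$ through $\pd_\tau\Xi$, $\Xi$ and $F$, with coefficients that are bounded together with all their derivatives. With either boundary condition, the inverse of the harmonic oscillator maps
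\[
\Sigma^i=\{F:\ Z^{i_1}\pd_Z^{i_2}F\in L^2(\R_+)\text{ for }i_1+i_2\le i\}
\]
boundedly into $\Sigma^{i+2}$. By induction on $i$, all derivatives of $e^{Z^2/8}\Xi$ in $(\tau,x,y)$ are $O(e^{\gamma\tau})$ in every $\Sigma^i$. This is \eqref{class}.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop-app}]
Take $\kappa$ from Lemma \ref{lem-spec} with $\sigma_0=qs+2$. Let $\omega$ be an eigenvalue of $L_\kappa$ with real part $\sigma=\sigma(\kappa)$, and let $\Xi_*$ be an eigenfunction. By the regularity argument just given, $e^{Z^2/8}\Xi_*$ decays rapidly with all derivatives. Also $f_*\not\equiv0$, since otherwise the first equation would give $h_*=0$.

Define $\Xi_{0,0}$ and $\Xi_{1,0}$ as in the statement. Since $\cM$ is quadratic and vanishes at $\Xi_{0,0}$, we can write
\[
\cM(\Xi_{0,0}+\Xi)=\cM_1\Xi+\cM_2(\Xi,\Xi),\qquad\cB(\Xi)=\cB_1\Xi+\cB_2(\Xi,\Xi),
\]
with $\cM_1,\cB_1$ linear and $\cM_2,\cB_2$ bilinear. We have $\cM_1\Xi_{1,0}=0$. For all other pairs $(j,l)$ we solve, by induction on $j+l$,
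\begin{equation}\label{rec}
\cM_1\Xi_{j,l}=-\sum\cM_2(\Xi_{j',l'},\Xi_{j'',l''})-\cB_1\Xi_{j,l-1}-\sum\cB_2(\Xi_{j',l'},\Xi_{j'',l''}).
\end{equation}
In the first sum, the two pairs of indices add up to $(j,l)$ and neither is $(0,0)$. In the second sum they add up to $(j,l-1)$. Terms with a negative index are absent. By (B1) and the inclusion $\cS_{j',l'}\cS_{j'',l''}\subset\cS_{j'+j'',l'+l''}$, the right side of \eqref{rec} belongs to $\cS_{j,l}$.

Suppose that $j\ge1$. Then the right side is supported where $\chi_1=1$, and it has only modes $|n|\le j$. For these modes,
\[
\sigma(n\kappa)<j\sigma+l/2 .
\]
This is clear for $n=0$. It holds for $|n|=1$ because $(j,l)\ne(1,0)$, and for $|n|\ge2$ by Lemma \ref{lem-spec}. Lemma \ref{lem-solve}, applied to each mode, gives $\Xi_{j,l}\in\cS_{j,l}$. The solution formula preserves supports in $(x,y)$, and it maps real functions to real functions.

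Suppose that $j=0$, so that $l\ge1$. On functions independent of $Y$,
\[
\cM_1(\sff,\sg)=\big((\pd_\tau+\sH)\sff,\ (\pd_\tau+\sH-1)\sg-\chi_1V''\sff\big).
\]
We solve first for $\sff_{0,l}$ and then for $\sg_{0,l}$, using the last assertion of Lemma \ref{lem-solve}. Each term in the source for $\sff_{0,l}$ either contains some $\sff_{0,l'}$ with $l'<l$, or falls under (B2). Since $\sff_{0,0}=0$, induction and Lemma \ref{lem-solve} with $\gamma=q-1/2$ give $\sff_{0,l}\in\cS_{0,2q-1}$.

All the profiles satisfy $\pd_Z\sff_{j,l}=\sg_{j,l}=0$ at $Z=0$, so $\Phi^\flat$ satisfies the wall conditions. Finally, insert the sum over $j\sigma+l/2<P$ into $\cM+\cB$, and group the terms by their indices as in \eqref{rec}. Every group with $j\sigma+l/2<P$ cancels. Finitely many groups remain, each in a class $\cS_{j,l}$ with $j\sigma+l/2\ge P$. This proves the proposition, and completes the proof of Theorem \ref{thm3}.
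\end{proof}

\end{document}
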